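\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\newcommand{\tok}{\textup{tok}}
\newcommand{\F}{\mathbb{F}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{Three-manifolds out of random gluings of tetrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dunfield and Thurston proved that gluing the faces of $N$ tetrahedra at random rarely produces a manifold. We determine how rarely, and which manifolds appear. Up to isomorphism, there are $(\alpha+o(1))^N N^{N/3}$ gluings which are closed connected oriented three-manifolds, for an explicit constant $\alpha=1.3360\ldots$ All but a superexponentially small proportion of them are connected sums of about $N/3$ copies of $S^2\times S^1$ with a manifold whose fundamental group has small rank.
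\end{abstract}

\section{Introduction}

Every closed oriented three-manifold is obtained from finitely many oriented tetrahedra by gluing their faces in pairs with orientation reversing affine maps. Conversely, such a gluing is a manifold away from its vertices, whose links are closed surfaces of any genus. As is usual in three-dimensional topology, we call {\it triangulation} a connected gluing whose links are all spheres. Two faces of the same tetrahedron may thus be glued together, and there may be a single vertex.

Choosing the gluing uniformly is the most direct way to look for a random three-manifold. N.~Dunfield and W.~Thurston \cite[\S 2]{DT} proved that the probability of getting a manifold tends to zero with the number of tetrahedra, and turned to random Heegaard splittings. This leaves two questions open: how many gluings are manifolds, and which manifolds do they typically give? Related questions have been answered in two neighboring models. B.~Petri and J.~Raimbault \cite{PR} removed neighborhoods of the vertices of a random gluing and showed that the resulting manifold with boundary is almost always hyperbolic. Gluings whose vertices are properly colored with four colors were studied by V.~Rivasseau \cite{Riv} and by G.~Chapuy and G.~Perarnau \cite{CP}. The latter proved that $N^{N/6}e^{O(N)}$ of them are manifolds and that these typically have $o(N)$ vertices. For unrestricted gluings, to our knowledge, not even the exponent of $N^N$ was known.

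We answer both questions. Let $t(N)$ be the number of triangulations with $N$ tetrahedra, up to orientation preserving combinatorial isomorphism, and set
$$\gamma=\frac{570+126\sqrt{21}}{59}=19.4475\ldots,\qquad \alpha=\Big(\frac{\gamma}{3e}\Big)^{1/3}=1.3360\ldots$$

\begin{theo}
\label{theocount}
As $N$ tends to infinity, $t(N)=(\alpha+o(1))^N N^{N/3}$.
\end{theo}

\begin{theo}
\label{theotopo}
For every $\varepsilon>0$ there exists $c>0$ such that the following holds for $N$ large enough. Apart from a proportion at most $N^{-cN}$, the triangulations with $N$ tetrahedra are homeomorphic to connected sums $M_0\,\#\,k(S^2\times S^1)$, where $|k-N/3|\leq\varepsilon N$ and $\pi_1(M_0)$ is generated by at most $\varepsilon N$ elements.
\end{theo}

Theorem \ref{theocount} gives the rate in the theorem of Dunfield and Thurston.

\begin{cor}
\label{corproba}
A uniformly random orientation reversing gluing of all the faces of $N$ tetrahedra is a triangulation with probability $(e\alpha/12+o(1))^N N^{-2N/3}$, where $e\alpha/12=0.3026\ldots$
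\end{cor}

Theorem \ref{theotopo} shows that the manifolds one usually studies have a smaller exponent.

\begin{cor}
\label{corrare}
There exists $c>0$ such that, for $N$ large enough, at most $N^{(1/3-c)N}$ triangulations with $N$ tetrahedra have fewer than $N/4$ prime summands $S^2\times S^1$. This bound applies to the triangulations of any fixed manifold, and to those of all irreducible manifolds and all rational homology spheres taken together.
\end{cor}

Whether the three-sphere has only exponentially many triangulations is a well known question from discrete quantum gravity, popularized by M.~Gromov, see \cite{DJ,Gro,BZ,DP}. Corollary \ref{corrare} does not answer it.

The proofs rely on a potential attached to a partial gluing: the sum, over its vertices, of the largest number of corners which one tetrahedron has at that vertex. Gluing two faces far from each other lowers the potential by at least three, which explains the exponent $1/3$. The other identifications contribute only an exponential factor. In a typical triangulation these must waste almost no potential, and this forces almost every tetrahedron to lie in one of four kinds of small blocks.

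The principle that local identifications are cheap goes back to \cite{DJ,Mog}, see also \cite{BZ}. Planarity of the links is also the main input of \cite{CP}, and counting by means of separators is a known technique for graphs, see \cite{DN}. The conical faces out of which we build spheres are familiar from the work of W.~Jaco and J.~H.~Rubinstein \cite{JR}.

Section \ref{secblocks} introduces the potential and the blocks, and describes the gluings which locally waste no potential. In section \ref{seccount} we first deduce the corollaries from the theorems. We then show that almost every triangulation is essentially made of blocks, see Theorem \ref{theostructure}, and derive Theorems \ref{theocount} and \ref{theotopo}.

\section{Gluings and blocks}
\label{secblocks}

\subsection{Gluings of tetrahedra}
\label{subsecgluings}

Our tetrahedra are labeled and oriented. Each has four numbered {\it corners} and four triangular {\it faces}. A {\it pairing} consists of two distinct faces together with one of the three orientation reversing bijections between their corners. A {\it gluing} $A$ is a finite set of tetrahedra together with a set of pairings, no two of which involve the same face. A face involved in no pairing is {\it free}, and $A$ is {\it closed} if it has no free face. A {\it subgluing} consists of some of the tetrahedra and some of the pairings between them.

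The {\it dual graph} of $A$ has the tetrahedra as nodes and the pairings as edges, and $A$ is connected if this graph is. The {\it corner graph} has the corners as nodes and three edges for each pairing, joining the corners which it matches. Its components are the {\it vertices} of $A$. Loops and double edges count as cycles in all our graphs. We denote by $V(A)$ the number of vertices of $A$ and by $f(A)$ its number of free faces.

A closed gluing $X$ of $N$ tetrahedra defines a cell complex $|X|$, say with $E(X)$ edges. The link of each vertex is a closed connected oriented surface and
\begin{equation}
\label{eqeuler}
V(X)-E(X)+N=\chi(|X|)=\text{sum of the genera of the links}.
\end{equation}
The space $|X|$ is a manifold if and only if this number vanishes, see \cite[\S 3.2]{Thu}. We then call $X$ a {\it manifold gluing}. Its corner graph is dual to the links, hence planar.

The group of relabelings has order $N!\,12^N$, and the stabilizer of a connected gluing has order at most $12N$. The number $a(N)$ of connected manifold gluings of $N$ given tetrahedra thus satisfies
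\begin{equation}
\label{eqlabels}
\frac{a(N)}{N!\,12^N}\leq t(N)\leq 12N\,\frac{a(N)}{N!\,12^N}.
\end{equation}
The same holds for any class of triangulations closed under isomorphism.

We use planarity through the following theorem. Here and below, the constants implied by $O(\cdot)$ are absolute.

\begin{theo}[Lipton and Tarjan \cite{LT}]
\label{theoLT}
For every $s\geq1$, one can remove $O(n/\sqrt s)$ nodes from a planar graph with $n$ nodes so that no remaining component has more than $s$ nodes.
\end{theo}

\subsection{Tokens and tight gluings}
\label{subsectokens}

\begin{defi}
Let $T$ be a tetrahedron or a face of a gluing $A$. Its set of tokens $\tok(T)$ consists of the pairs $(v,i)$, where $v$ is a vertex of $A$, $i\geq1$ and $T$ has at least $i$ corners in $v$. The potential $\Phi(A)$ is the number of distinct tokens of the tetrahedra of $A$.
\end{defi}

A tetrahedron has four tokens, each of its faces has three of them, and paired faces have the same tokens. Moreover $\Phi(A)=\sum_v\mu(v)$, where $\mu(v)$ is the largest number of corners which one tetrahedron has in $v$. In particular $\Phi(A)\geq V(A)$.

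We say that two faces $F,F'$ are {\it near} in $A$ if some tetrahedron shares a vertex with $F$ and a vertex with $F'$, and that they are {\it far} otherwise. If no vertex has more than $s$ corners, then at most $3s\cdot4s\cdot3=36s^2$ faces are near a given one.

\begin{lemma}
\label{lemmafar}
Adding a pairing to a gluing does not increase its potential. If the two faces are far, the potential drops by at least three.
\end{lemma}

\begin{proof}
The first claim holds because $\mu$ is subadditive when vertices merge. Assume that the faces $F,F'$ are far and let $U,U'$ be the sets of vertices which they meet. These sets are disjoint and no tetrahedron meets both. Let $w$ be a vertex of the new gluing which contains $j\geq1$ corners of $F$, hence also $j$ corners of $F'$. Let $x$ (resp. $x'$) be the sum of $\mu$ over the members of $U$ (resp. $U'$) contained in $w$. Then $x,x'\geq j$ and $\mu(w)\leq\max(x,x')\leq x+x'-j$. The result follows by summing over $w$.
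\end{proof}

The $n$ tetrahedra of a connected gluing $A$ can be ordered so that each one but the first is paired with an earlier one. Each of these brings at most one new token, so that $\Phi(A)\leq n+3$.

\begin{defi}
A connected gluing $A$ of $n$ tetrahedra is tight if $\Phi(A)=n+3$ and loose otherwise. Given an integer $L\geq3$, a gluing is $L$-tight if its vertices have at most $L$ corners and all its connected subgluings with at most $24L^2$ tetrahedra are tight.
\end{defi}

The potential of a subgluing is computed here with its own vertices.

\begin{lemma}
\label{lemmapaths}
Let $Y$ be an $L$-tight gluing, and consider simple paths and simple cycles of its dual graph with at most $6L$ tetrahedra. Then,

1) The tetrahedra of such a path have pairwise distinct sets of tokens.

2) A token of both ends of such a path is a token of all its tetrahedra and of all the faces which it crosses.

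3) All the faces crossed by such a cycle have the same tokens.
\end{lemma}

\begin{proof}
Let $T_0,\dots,T_m$ be such a path. Let $B$ consist of the tetrahedra which share a vertex with some $T_i$ and of all the pairings of $Y$ between them. This subgluing is connected and has at most $24L^2$ tetrahedra, so it is tight. Every vertex of $Y$ met by the path is a vertex of $B$, so that each $T_i$ has the same tokens in $B$ as in $Y$. We may order the tetrahedra of $B$ as above, starting with $T_0,\dots,T_m$. By tightness, each $T_i$ has a token which no earlier one has. This proves 1).

For $i\geq1$, the face crossed between $T_{i-1}$ and $T_i$ therefore has tokens $\tok(T_{i-1})\cap\tok(T_i)$. The remaining token of $T_i$ is new, so that a token which has been lost along the path never comes back. This proves 2).

The third part is clear for a loop. In a longer cycle, take a crossed face and apply 2) to the path obtained by deleting its pairing. Its three tokens belong to all the other crossed faces.
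\end{proof}

Two tetrahedra which share a vertex are joined by a simple path with at most $L$ tetrahedra, to which Lemma \ref{lemmapaths} applies.

\subsection{Blocks and assemblies}
\label{subsecblocks}

We describe blocks by writing letters on their corners. These letters only matter up to renaming, and each block has its own.

\begin{defi}
A single is a tetrahedron lettered $aabb$, with no pairing. A ring of size $k\in\{1,2,3\}$ consists of $k$ tetrahedra, lettered by the first $k$ of the words $aabc$, $abbc$, $abcc$, whose $2k$ faces lettered $abc$ are paired so that letters match and the dual graph is a cycle. A block is a single or a ring.
\end{defi}

A ring of size one is thus a tetrahedron folded along its edge $bc$. A {\it hinge} is an edge of a tetrahedron of a block whose ends carry the same letter. The unpaired faces of a block are exactly those containing a hinge. We call them {\it outer faces}, and the corner opposite to the hinge is the {\it apex}. An outer face is {\it heavy} if the letter of its apex is that of some hinge of the block, {\it light} if the block is a ring of size one, and {\it neutral} otherwise. The following table counts these faces, as well as the block structures on a given set of tetrahedra.
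\begin{center}
\begin{tabular}{l|c|c|c|c|c}
 & tetrahedra & heavy & light & neutral & structures\\ \hline
single & 1 & 4 & 0 & 0 & 3\\
ring of size one & 1 & 0 & 2 & 0 & 6\\
ring of size two & 2 & 2 & 0 & 2 & 144\\
ring of size three & 3 & 6 & 0 & 0 & 3456
\end{tabular}
\end{center}
To check the last column for a ring of size $k$, assign distinct doubled letters to its tetrahedra, in $3$, $6$ or $6$ ways, and letter each tetrahedron in one of $12$ ways. The order $a,b,c$ is positive on one face $abc$ of each tetrahedron and negative on the other, so that there are $(k-1)!$ choices of pairings. It remains to divide by the six renamings.

It follows that the number of ways to form, out of $N$ tetrahedra, $s$ singles and $r_k$ rings of size $k$ while leaving $h$ tetrahedra unused is
\begin{equation}
\label{eqblocks}
\frac{N!\;12^{N-h}}{h!\cdot4^s s!\cdot2^{r_1}r_1!\cdot2^{r_2}r_2!\cdot3^{r_3}r_3!}.
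\end{equation}

\begin{lemma}
\label{lemmacone}
In a ring, all the corners with a given letter lie in one vertex. Moreover, the two sides through the apex of a light or neutral face are identified by the pairings of the ring.
\end{lemma}

\begin{proof}
Follow a letter once around the cycle. Each of its corners lies on a face $abc$, and the chain of identifications is broken at most once, in the tetrahedron where the letter is doubled. This proves the first claim. If $aab$ is a light or neutral face of $T$, then $b$ is nowhere doubled. Any other tetrahedron of the ring thus has a unique edge $ab$, common to its two faces $abc$, and going around the cycle identifies the two edges $ab$ of $T$.
\end{proof}

\begin{defi}
An assembly is a gluing made of specified disjoint blocks, of idle tetrahedra all of whose faces are free, and of pairings between outer faces which match the apexes. These are called outer pairings. The block graph has the blocks as nodes and the outer pairings as edges.
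\end{defi}

Two outer faces admit exactly one outer pairing. We shall use two graphs whose nodes are the outer faces and in which paired faces are joined.

In the first one, we also join the two faces which contain any given hinge. Its components are called {\it lines}. All the hinges along a line are identified.

In the second one, we instead join the two neutral faces of each ring of size two. Its components are called {\it wires}. By Lemma \ref{lemmacone}, all the apexes along a wire lie in one vertex.

Lines and wires are paths or cycles. The ends of a line are free faces, while each end of a wire is a heavy face, a light face or a free neutral face. When we name the two ends of a wire, they are meant to be distinct.

\begin{prop}
\label{propassembly}
Every $L$-tight gluing $Y$ contains an assembly on the same tetrahedra with $O(f(Y)+V(Y))$ free faces, whose block graph has no cycle of length less than $2L$ and which has no heavy-heavy wire.
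\end{prop}

\begin{proof}
Write $f=f(Y)$ and letter each corner by its vertex in $Y$. We first show that all but $O(f+V(Y))$ tetrahedra lie in blocks.

{\it Tetrahedra with a token $(v,3)$.} By Lemma \ref{lemmapaths}, any two of them with the same $v$ are joined by a simple path which crosses only faces $vvv$. The inner tetrahedra of this path are lettered $vvvv$, and at most one tetrahedron is lettered in this way. At most five tetrahedra therefore have the token $(v,3)$, which makes at most $5V(Y)$ in total.

{\it Tetrahedra with exactly three vertices.} A tetrahedron $aabc$ has two faces $abc$. The pairings between such faces group these tetrahedra into paths and cycles. In each group the three vertices are constant, so that only three sets of tokens are possible. By Lemma \ref{lemmapaths}, a group has at most three tetrahedra, with distinct doubled letters. The cycles are thus rings. Each path has two end faces, which are free or paired with a tetrahedron having four vertices.

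{\it Tetrahedra with four vertices.} Let $n$ be their number and $n_v$ the number of those which meet the vertex $v$. Each of the latter has three faces meeting $v$. Such a face leads, directly or through one of the above paths, to a free face or to another such face. The second case defines the edges of a graph on these $n_v$ tetrahedra. A cycle of this graph would give a simple cycle of the dual graph, with at most $L$ tetrahedra, which crosses two faces having distinct tokens. By Lemma \ref{lemmapaths} the graph is thus a forest. At least $n_v$ of the $3n_v$ faces then lead to distinct free faces meeting $v$. Summing over $v$ gives $4n\leq3f$. Consequently, there are at most $(f+4n)/2\leq2f$ paths in the previous case.

{\it Tetrahedra $aabb$.} If two faces of such a tetrahedron are paired with each other, they have the same tokens, say those of $aab$. By Lemma \ref{lemmapaths}, no other tetrahedron then has the token $(a,2)$. This happens at most $V(Y)$ times. We declare the other tetrahedra $aabb$ to be singles.

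Let $Z$ be obtained by deleting the pairings which involve a tetrahedron outside these blocks. Pairings respect vertices, so they match the apexes of outer faces. Hence $Z$ is an assembly with $O(f+V(Y))$ free faces.

Its block graph has no loop, since the outer faces of a ring have pairwise distinct sets of tokens. Any other cycle of length less than $2L$ would lift to a simple cycle of the dual graph with at least two and at most $6L$ tetrahedra. By Lemma \ref{lemmapaths}, all the faces which it crosses would carry the same word $aab$. Among the tetrahedra of blocks, only those lettered $aabb$ have two such faces. Two adjacent tetrahedra would then have the same tokens, which is impossible.

Finally, suppose that some wire is heavy-heavy and let $b$ be the vertex containing its apexes. The wire passes through at most $L/2$ rings of size two, so it follows a simple path of the block graph. Both end blocks contain a tetrahedron with the token $(b,2)$. These two tetrahedra are joined along the wire by a simple path with at most $L+6\leq6L$ tetrahedra. But the faces of the wire do not have the token $(b,2)$, which contradicts Lemma \ref{lemmapaths}.
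\end{proof}

\section{Number and topology of manifold gluings}
\label{seccount}

\subsection{Regular assemblies}
\label{subsecregular}

\begin{defi}
An assembly $Z$ on $N$ tetrahedra is $(L,\varepsilon)$-regular, where $L\geq3$, if:

1) Its vertices have at most $L$ corners and $f(Z)\log L\leq\varepsilon N$.

2) Its block graph has no cycle of length less than $2L$.

3) It has no heavy-heavy wire and at most $\varepsilon N$ light-light wires.
\end{defi}

Both main theorems rest on the following result, proved in \S \ref{subseccompletions}.

\begin{theo}
\label{theostructure}
For every $\varepsilon>0$ there exist $L\geq3$ and $\delta>0$ such that, for $N$ large enough, all but at most $N^{(4/3-\delta)N}$ manifold gluings of $N$ given tetrahedra contain an $(L,\varepsilon)$-regular assembly on these tetrahedra.
\end{theo}

Given an assembly, we keep the notation $s,r_1,r_2,r_3,h$ of (\ref{eqblocks}). We denote by $\beta=s+r_1+r_2+r_3$ its number of blocks, by $q$ its number of outer pairings and by $u$ its number of heavy-light wires.

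\begin{lemma}
\label{lemmaregular}
Let $Z$ be an $(L,\varepsilon)$-regular assembly on $N$ tetrahedra. Then,

1) No line and no wire is a cycle.

2) Up to errors $O(\varepsilon N)$, we have $u=2r_1=4s+2r_2+6r_3$, $N=s+r_1+2r_2+3r_3$ and
$$q-\beta=N-(r_1+r_2+r_3)=N/3.$$

3) $\Phi(Z)\leq N+3h+3\beta-3q$.
\end{lemma}

\begin{proof}
1) One vertex contains an end of each hinge of a given line, and one vertex contains all the apexes of a given wire. A closed line or wire would thus give a cycle of length at most $L$ in the block graph.

2) There are $O(\varepsilon N)$ wires which are not heavy-light, and $4h\leq f(Z)\leq\varepsilon N$. Counting light faces, heavy faces and tetrahedra gives the first equalities. They imply $N=3(s+r_2+2r_3)+O(\varepsilon N)$. Counting outer faces gives $q=2s+r_1+2r_2+3r_3+O(\varepsilon N)$. Hence $q-\beta$ and $N-(r_1+r_2+r_3)$ both equal $s+r_2+2r_3+O(\varepsilon N)$.

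3) Before any outer pairing is made, there are $\beta+h$ components and the potential is at most $N+3h+3\beta$. Add the outer pairings one by one. If one of them joined near faces, their tetrahedra would already be connected by at most $2L-2$ pairings, and the block graph would have a cycle of length less than $2L$. We conclude with Lemma \ref{lemmafar}.
\end{proof}

Before going further, we deduce the two corollaries from the main theorems.

\begin{proof}[Proof of Corollary \ref{corproba}]
There are $(4N-1)!!\,3^{2N}=(12N/e)^{2N}e^{o(N)}$ closed gluings. By (\ref{eqlabels}) and Theorem \ref{theocount}, $a(N)=(12N/e)^N\alpha^NN^{N/3}e^{o(N)}$. The quotient is as claimed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corrare}]
Let $c'$ be given by Theorem \ref{theotopo} for $\varepsilon=1/12$. There are at most $N^{-c'N}t(N)$ such triangulations, so by Theorem \ref{theocount} we may take $c=c'/2$.
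\end{proof}

\subsection{Completions of a gluing}
\label{subseccompletions}

\begin{prop}
\label{propcompletions}
Let $Y$ be a gluing of $N$ tetrahedra whose vertices have at most $L$ corners, $L\geq2$, and let $D\geq0$. Then the number of manifold gluings of these tetrahedra which contain $Y$ and have at least $D$ vertices is at most
$$L^{O(f(Y))}\,(4N)^{(\Phi(Y)-D)/3}.$$
\end{prop}

\begin{proof}
Write $f=f(Y)$ and let $X$ be such a manifold gluing. Consider the graph whose nodes are the vertices of $Y$ meeting a free face, with three edges for each pairing of $X\setminus Y$. It is a minor of the corner graph of $X$, hence planar. It has at most $3f$ nodes, of degree at most $3L$.

For every $j\geq0$, apply Theorem \ref{theoLT} to this graph with $s=4^jL^2$, and let $Q_j\subset X\setminus Y$ be the set of pairings which contribute an edge at a removed node. Then $|Q_j|=O(2^{-j}f)$ and the vertices of $X\setminus Q_j$ have at most $4^jL^3$ corners. Define the {\it level} $\ell(p)$ of a pairing $p\in X\setminus Y$ as the least $j\geq0$ such that $p\notin Q_i$ for all $i\geq j$. We have
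\begin{equation}
\label{eqlevels}
\sum_p\ell(p)\leq\sum_{j\geq0}(j+1)|Q_j|=O(f).
\end{equation}

Fix an order on the $4N$ faces and call {\it leading} the smaller face of each pairing of $X\setminus Y$. Add these pairings to $Y$ by increasing level, breaking ties by the order of the leading faces. Call a pairing near or far according to the position of its faces just before it is added. By Lemma \ref{lemmafar} and since $\Phi(X)\geq D$, at most $(\Phi(Y)-D)/3$ pairings are far. The gluing built before $p$ is contained in $X\setminus Q_{\ell(p)}$. At that time, at most $36\cdot16^{\ell(p)}L^6$ faces are thus near the leading face of $p$.

We now encode $X$. We first record which free faces of $Y$ are leading and, for each of them, the level of its pairing and whether it is near or far. By (\ref{eqlevels}) there are $e^{O(f)}$ possible records. The record determines the order in which the leading faces are treated. Following this order, we then specify the second face of each pairing and one of three bijections. For a far pairing there are at most $4N$ choices of face. For a near one the gluing built so far is known, so that there are at most $36\cdot16^{\ell(p)}L^6$ choices. By (\ref{eqlevels}), the product of the latter numbers is $L^{O(f)}$.
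\end{proof}

\begin{proof}[Proof of Theorem \ref{theostructure}]
Let $L\geq3$ and $\eta>0$ be chosen later, and set $R=24L^2$. Call a manifold gluing {\it exceptional} if it has at least $\eta N$ vertices, or if it contains at least $\eta N$ disjoint loose subgluings with at most $R$ tetrahedra each.

Proposition \ref{propcompletions}, applied to the gluing with no pairing, bounds the number of exceptional gluings of the first kind by $e^{O(N)}N^{(4-\eta)N/3}$.

For one of the second kind, keep only the pairings of these loose subgluings. We get a gluing $Y$ of the $N$ tetrahedra with, say, $\kappa$ components. Each has at most $R$ tetrahedra and $\Phi(Y)\leq N+3\kappa-\eta N$. There are at most $2^NN^{N-\kappa}$ partitions of the tetrahedra into $\kappa$ parts, and each carries at most $(12R+1)^{4N}$ such gluings. Each $Y$ has at most $R^{O(N)}N^{\kappa+(1-\eta)N/3}$ completions by Proposition \ref{propcompletions}. Summing over $\kappa$, we find at most $R^{O(N)}N^{(4-\eta)N/3}$ exceptional gluings in total. For $N$ large, this is less than $N^{(4/3-\delta)N}$ with $\delta=\eta/4$.

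Let now $X$ be a manifold gluing which is not exceptional. Choose a maximal family of disjoint loose subgluings with at most $R$ tetrahedra, and delete the $O(R\eta N)$ pairings which involve their tetrahedra. By Theorem \ref{theoLT} applied to the corner graph, after deleting $O(N/\sqrt L)$ further pairings all vertices have at most $L$ corners. The resulting gluing $Y$ is $L$-tight, because the family was maximal and a tetrahedron with no pairing is tight. Moreover $V(Y)\leq V(X)+3f(Y)/2$.

Proposition \ref{propassembly} thus provides an assembly $Z\subset X$ with $O(N/\sqrt L+R\eta N)$ free faces. The vertex of $Z$ containing the apexes of a light-light wire meets no outer face outside this wire, hence no free face. It is therefore a vertex of $X$, and there are at most $V(X)\leq\eta N$ such wires. Taking $L$ large and then $\eta$ small makes $Z$ $(L,\varepsilon)$-regular.
\end{proof}

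\subsection{Proof of Theorem \ref{theocount}}
\label{subseccountproof}

For a vector $x=(s,r_1,r_2,r_3,u)$ of non-negative integers, set
$$W(x)=\frac{(u+r_2)!}{4^ss!\cdot2^{r_1}r_1!\cdot r_2!\cdot3^{r_3}r_3!}.$$
When its entries are $O(N)$, Stirling's formula gives
\begin{equation}
\label{eqstirling}
W(x)=N^{u-s-r_1-r_3}\exp\big(N\psi(x/N)+O(\log N)\big),
\end{equation}
where, with $g(z)=z\log z-z$, the continuous function $\psi$ is defined by
$$\psi(x)=g(u+r_2)-g(s)-g(r_1)-g(r_2)-g(r_3)-s\log4-r_1\log2-r_3\log3.$$
Let $\Pi$ be the set of non-negative real vectors such that $u=2r_1=4s+2r_2+6r_3$ and $s+r_1+2r_2+3r_3=1$.

\begin{lemma}
\label{lemmamax}
The maximum of $\psi$ on $\Pi$ is $\log\alpha$. It is reached at a unique point $x^*$, whose coordinates are positive.
\end{lemma}

\begin{proof}
On the cone over $\Pi$, take as coordinates $s$, $r_3$ and $m=s+r_2+2r_3$. Then $r_1=m+s+r_3$, $r_2=m-s-2r_3$ and $\Pi$ is the slice $m=1/3$. The number $\sigma=u+r_2$ equals $m+s+r_1+r_2+r_3$, so that
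$$H:=\psi-g(m)=m\log\frac{\sigma}{m}+s\log\frac{\sigma}{4s}+r_1\log\frac{\sigma}{2r_1}+r_2\log\frac{\sigma}{r_2}+r_3\log\frac{\sigma}{3r_3}.$$
This function is homogeneous of degree one, and strictly concave on $\Pi$ by the log-sum inequality. Its derivatives are
$$\partial_sH=\log\frac{\sigma r_2}{8r_1s},\qquad\partial_{r_3}H=\log\frac{r_2^2}{6r_1r_3},\qquad\partial_mH=\log\frac{\sigma^3}{2mr_1r_2}.$$
The number $y=(5-\sqrt{21})/2\in(0,1)$ satisfies $(4-y)(1-y)=3$ and $(1-y)^2=3y$. The first two derivatives therefore vanish at the point $x^*$ of $\Pi$ where
$$(s:r_1:r_2:r_3:m:\sigma)=\big(3:18:12(1-y):4y:15-4y:12(4-y)\big).$$
This point is the unique maximum. There, $\sigma^3/(2mr_1r_2)=4(4-y)^3/\big((1-y)(15-4y)\big)=\gamma$. Euler's identity gives $H=m\log\gamma$, so that $\psi(x^*)=g(1/3)+\frac13\log\gamma=\log\alpha$.
\end{proof}

By (\ref{eqlabels}), we have to prove that $a(N)=N!\,12^NN^{N/3}\alpha^Ne^{o(N)}$.

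\medskip
{\it Lower bound.} Assume first that $N=3m$. Choose integers $s,r_3$ and set $r_1=m+s+r_3$, $r_2=m-s-2r_3$, $u=2r_1$, in such a way that $x/N$ tends to $x^*$. We build closed assemblies in three steps.

We first form the blocks, in the number of ways given by (\ref{eqblocks}) with $h=0$.

We then start from the singles and the rings of size three, which have $u_0=4s+6r_3=u-2r_2$ outer faces, and attach the rings of size two one at a time. Each is attached by one of its neutral faces to a free face of what has been built, and provides three new free faces. The outcomes correspond to sequences of $u_0$ rooted plane ternary trees with $r_2$ labeled inner nodes in total, together with a choice of neutral face for each node. By the Fuss--Catalan formula \cite[\S 7.5]{GKP}, their number is
$$2^{r_2}r_2!\,\frac{u_0}{u_0+3r_2}\binom{u_0+3r_2}{r_2}=2^{r_2}r_2!\,\frac{u_0}{u+r_2}\binom{u+r_2}{r_2}.$$
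At this stage there are $u$ free faces, each of which ends a wire starting at a heavy face. The block graph is a forest, so there are exactly $r_1=u/2$ lines, none of them closed.

We finally pair these $u$ faces with the light faces of the $r_1$ rings of size one, so as to get a single line. This can be done in $2^{2r_1-1}r_1!\,(r_1-1)!\geq u!/u$ ways.

Altogether, we have built at least $N!\,12^NW(x)N^{-O(1)}$ closed connected assemblies. Let us check that each of them, say $X$, is a manifold gluing.

All the hinges are identified, and so are the two ends of a hinge, by Lemma \ref{lemmacone}. Every other corner is identified within its ring either with an end of a hinge, or with the apex of a light or neutral face. Every wire has a heavy end, whose apex is in turn identified with an end of a hinge. Hence $V(X)=1$.

Hinges are only identified with hinges, so they form one edge of $|X|$. Label every other edge of a tetrahedron by its block and its pair of letters. There are $s+3(r_1+r_2+r_3)$ labels. The pairings inside rings preserve labels, and each of the $q=2s+r_1+2r_2+3r_3$ outer pairings identifies one label with another. Hence
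$$E(X)\geq1+s+3(r_1+r_2+r_3)-q=1+2r_1+r_2-s=N+1.$$
By (\ref{eqeuler}), $X$ is a manifold gluing and $E(X)=N+1$. The blocks are determined by the gluing together with the edge formed by the hinges, so each gluing arises at most $N+1$ times. Since $u-s-r_1-r_3=N/3$, the lower bound follows from (\ref{eqstirling}) and Lemma \ref{lemmamax}.

If $N=3m+j$ with $j\in\{1,2\}$, perform this construction with the first $3m$ tetrahedra. Turn the last $j$ into rings of size one and insert them in series into some pairing of a light face. This creates $j$ light-light wires, $3j$ labels and $j$ outer pairings. The same counts give $V(X)\leq1+j$ and $E(X)\geq3m+1+2j=N+1+j$. So $X$ is again a connected manifold gluing, from which the original one is recovered. Thus the lower bound holds for all $N$.

\medskip
{\it Upper bound.} Fix a small $\varepsilon>0$ and let $L$ be given by Theorem \ref{theostructure}. The gluings excluded by this theorem are negligible compared with the lower bound. It remains to count the $(L,\varepsilon)$-regular assemblies and their completions.

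Call a factor {\it small} if it is at most $\exp\big((\theta(\varepsilon)+o(1))N\big)$, where $\theta(\varepsilon)$ tends to zero with $\varepsilon$. If $k=O(\varepsilon N)$, then $N^k/k!$ and $\binom{O(N)}{k}$ are small.

Let $u'$ be the number of light-light wires, $w_1$ the number of wires containing exactly one heavy or light face, and $w_0$ the number of wires containing none. These numbers are $O(\varepsilon N)$, and so is $h$. We fix them, as well as $x=(s,r_1,r_2,r_3,u)$, at the cost of a polynomial factor. A wire passing through $j$ rings of size two has $j+1$, $j$ or $j-1$ pairings according as it contains two, one or no heavy or light faces. Thus
\begin{equation}
\label{eqq}
q=r_2+u+u'-w_0.
\end{equation}

The blocks are counted by (\ref{eqblocks}). Choosing the type of wire to which each heavy or light face belongs costs a small factor. There are then at most $u!\,N^{u'}$ ways to match the ends of the heavy-light and light-light wires. Since no wire is closed, it remains to distribute the rings of size two into $w=u+u'+w_1+w_0$ ordered lists, choosing a direction for each ring. The last $w_0$ lists are non-empty and interchangeable, so this leaves at most
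$$\frac{2^{r_2}r_2!}{w_0!}\binom{w+r_2}{r_2}$$
possibilities. Up to a small factor, there are therefore at most $N!\,12^NW(x)\,N^{u'-w_0-h}$ regular assemblies with these parameters.

By Lemma \ref{lemmaregular}, each of them satisfies $\Phi(Z)/3\leq N/3+h+\beta-q=O(\varepsilon N)$. Since $f(Z)\log L\leq\varepsilon N$, Proposition \ref{propcompletions} shows that it has at most $N^{N/3+h+\beta-q}$ completions, up to a small factor. By (\ref{eqq}) and (\ref{eqstirling}), the product of these two bounds is
\begin{equation}
\label{equpper}
N!\,12^N\,W(x)\,N^{N/3+s+r_1+r_3-u}=N!\,12^NN^{N/3}\exp\big(N\psi(x/N)+O(\log N)\big).
\end{equation}
By Lemma \ref{lemmaregular}, $x/N$ satisfies the equations of $\Pi$ up to $O(\varepsilon)$. By compactness and Lemma \ref{lemmamax}, $\psi(x/N)$ thus exceeds $\log\alpha$ by at most a quantity which tends to zero with $\varepsilon$. Since $\varepsilon$ is arbitrary, the theorem is proved. \qed

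\subsection{Proof of Theorem \ref{theotopo}}
\label{subsectopoproof}

Let $X$ be a connected manifold gluing which contains an $(L,\varepsilon)$-regular assembly $Z$ on its $N$ tetrahedra, and let $k$ be the number of summands $S^2\times S^1$ in the prime decomposition of $M=|X|$. We are going to prove that
\begin{equation}
\label{eqgoal}
k\geq N/3-O(\varepsilon N)\qquad\text{and}\qquad\textup{rank}\,\pi_1(M)\leq N/3+1+O(\varepsilon N).
\end{equation}
Writing $M=M_0\,\#\,k(S^2\times S^1)$, Grushko's theorem gives $\textup{rank}\,\pi_1(M)=k+\textup{rank}\,\pi_1(M_0)$. Since $\varepsilon$ is arbitrary, Theorem \ref{theotopo} then follows from Theorems \ref{theocount}, \ref{theostructure} and (\ref{eqlabels}).

No wire is heavy-heavy, so each outer pairing of $Z$ involves a light or neutral face. By Lemma \ref{lemmacone}, the two sides through the apex of the corresponding triangle of $M$ are identified. This triangle is thus the image of a disc whose boundary runs once along the hinge, and we call it a {\it cone}.

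Two cones on the same line have the same hinge in $M$. Their discs together define a map $S^2\to M$, which represents their sum as a cellular cycle with coefficients in $\F_2$. There are $q$ cones and, by Lemma \ref{lemmaregular}, at most $f(Z)$ lines. These spherical cycles therefore span a space of dimension at least $q-f(Z)$.

A three-chain whose boundary is a sum of cones is constant on each block. The boundaries in this space thus form a subspace of dimension at most $\beta+h$. Hence the classes of spheres span a subspace of $H_2(M;\F_2)$ of dimension at least
$$q-f(Z)-\beta-h=N/3-O(\varepsilon N).$$

The maps collapsing $M$ onto its prime summands identify $H_2(M;\F_2)$ with the direct sum of their second homology groups. The summands other than $S^2\times S^1$ are irreducible, so their second homotopy group vanishes by the sphere theorem, see \cite[Chapters 3 and 4]{Hem}. The classes of spheres therefore span a subspace of dimension at most $k$. This proves the first inequality of (\ref{eqgoal}).

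The group $\pi_1(M)$ is a quotient of the fundamental group of the dual graph, which is free of rank $N+1$. The rings give disjoint simple cycles of this graph. All but at most $f(Z)$ of them have an outer face which is paired in $Z$, say $aab$. For such a ring, slide each point where the cycle crosses a face $abc$ to the corner $a$ of that face. This deforms the cycle into the hinge $aa$, which bounds a cone, so that the cycle is null-homotopic in $M$. Contracting these disjoint cycles of the dual graph shows that
$$\textup{rank}\,\pi_1(M)\leq N+1-(r_1+r_2+r_3)+f(Z).$$
By Lemma \ref{lemmaregular}, this is the second inequality of (\ref{eqgoal}). \qed

\begin{rem}
1) The upper bound of \S \ref{subseccountproof} does not use connectedness. Corollary \ref{corproba} thus also gives the probability that a random gluing is a possibly disconnected manifold.

2) When three divides $N$, the triangulations built for the lower bound have one vertex. Along these values of $N$, Theorems \ref{theocount} and \ref{theotopo} therefore also hold for one-vertex triangulations.

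3) By (\ref{equpper}) and the uniqueness in Lemma \ref{lemmamax}, the proportions of the four kinds of blocks in a uniformly random triangulation are close to those given by $x^*$. In particular, the proportion of tetrahedra which are folded along an edge converges in probability to $6/(5+2\sqrt{21})=0.4235\ldots$

4) Every block contains an edge whose ends get identified, so our results do not describe the typical simplicial or colored triangulation. This is consistent with the smaller exponent $1/6$ found in \cite{CP}.
\end{rem}

\begin{thebibliography}{99}
\bibitem{BZ} B. Benedetti and G. M. Ziegler. On locally constructible spheres and balls. {\it Acta Math.} 206 (2011), 205--243.
\bibitem{CP} G. Chapuy and G. Perarnau. On the number of coloured triangulations of $d$-manifolds. {\it Discrete Comput. Geom.} 65 (2021), 601--617.
\bibitem{DT} N. M. Dunfield and W. P. Thurston. Finite covers of random 3-manifolds. {\it Invent. Math.} 166 (2006), 457--521.
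\bibitem{DJ} B. Durhuus and T. J\'onsson. Remarks on the entropy of 3-manifolds. {\it Nuclear Phys. B} 445 (1995), 182--192.
\bibitem{DP} B. Durhuus and M. Pavelka. Counting triangulated 3-spheres, nuclei, and polyhedra. Preprint arXiv:2611.16518, 2026.
\bibitem{DN} Z. Dvo\v{r}\'ak and S. Norine. Small graph classes and bounded expansion. {\it J. Combin. Theory Ser. B} 100 (2010), 171--175.
\bibitem{GKP} R. L. Graham, D. E. Knuth and O. Patashnik. {\it Concrete Mathematics}, second edition. Addison-Wesley, 1994.
\bibitem{Gro} M. Gromov. Spaces and questions. {\it Geom. Funct. Anal.}, Special Volume, Part I (2000), 118--161.
\bibitem{Hem} J. Hempel. {\it 3-Manifolds}. Annals of Mathematics Studies 86, Princeton University Press, 1976.
\bibitem{JR} W. Jaco and J. H. Rubinstein. 0-efficient triangulations of 3-manifolds. {\it J. Differential Geom.} 65 (2003), 61--168.
\bibitem{LT} R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. {\it SIAM J. Comput.} 9 (1980), 615--627.
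\bibitem{Mog} T. Mogami. A bound on the number of graphs in 3D simplicial gravity. {\it Progr. Theoret. Phys.} 94 (1995).
\bibitem{PR} B. Petri and J. Raimbault. A model for random three-manifolds. {\it Comment. Math. Helv.} 97 (2022), 729--768.
\bibitem{Riv} V. Rivasseau. Spheres are rare. {\it Europhys. Lett.} 102 (2013), 61001.
\bibitem{Thu} W. P. Thurston. {\it Three-Dimensional Geometry and Topology}, Volume 1. Princeton University Press, 1997.
\end{thebibliography}

\end{document}
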